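\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\VV}{\mathbb V}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\fq}{\mathfrak q}\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\ol}{\overline}\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
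\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}

\title[Hybrid orbits in families of varieties]{Hybrid orbits in families of smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
We extend the hybrid theorem of Richard and Yafaev from Shimura varieties of abelian type to the cohomology, in any degree, of an arbitrary smooth projective family. The CM fields which occur in the added cohomology must have a common split prime or a common zero-free half-plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

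The Mordell--Lang theorem for a subvariety of an abelian variety deals with two kinds of points at once: torsion points, and the points of a finitely generated group. In a Shimura variety their roles are played by special points and by Hecke orbits. The Andr\'e--Oort conjecture, on special points, was completed in~\cite{Ts} for abelian type and in~\cite{PST} in general. The generalised Andr\'e--Pink--Zannier conjecture, on Hecke orbits, was proved for abelian type in~\cite{RY1}, after work of Orr~\cite{Or1}. Richard and Yafaev united the two statements in their \emph{hybrid conjecture}, and proved it in~\cite{RY2} for abelian type: an irreducible subvariety in which the points of one hybrid orbit are Zariski dense is weakly special.

This theorem has since been extended to universal abelian varieties~\cite{RY3,Ri}. The note~\cite{ADEF} also cites a very recent preprint, which we have not seen, on the Zilber--Pink conjecture for mixed Shimura varieties. All these statements take place inside a pure or mixed Shimura variety.

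The period space of a general family of varieties is not a Shimura variety. It need not be algebraic, and no Galois group acts on it. Klingler~\cite{Kl} nevertheless conjectures that a variation of Hodge structure with a Zariski dense set of CM points comes from a Shimura variety. For Calabi--Yau threefolds, the scarcity of CM points was predicted by Gukov and Vafa~\cite{GV}. The general results known to us in this setting, such as~\cite{BKU}, concern Hodge loci of positive dimension and do not apply to points.

In this article we carry the hybrid theorem over to arbitrary smooth projective families. We use Andr\'e's motives~\cite{An}, and write $\langle A\rangle$ for the Tannakian category generated by the motive of a complex abelian variety~$A$. We fix a complex abelian variety $A_0\neq0$.

\begin{definition}
Let $\cE$ be a set of Galois number fields. A motive over~$\C$ is \emph{$\cE$-hybrid} if it lies in $\langle A_0\times A\rangle$ for some CM abelian variety~$A$ whose Mumford--Tate group is split by a member of~$\cE$. When $\cE$ consists of all Galois number fields, we say \emph{hybrid}.
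\end{definition}

For instance, $h^k(X)$ is hybrid if $X$ is the image of a product of curves whose Jacobians have only simple factors which are CM or are factors of~$A_0$. Under the Hodge conjecture, being hybrid is a property of the Hodge structure.

\begin{definition}
Let $\VV$ be a polarisable integral variation of Hodge structure on an irreducible complex variety~$B$, with connected algebraic monodromy group~$H$. The period map sends the universal cover of the smooth locus of~$B$ into one orbit of $H(\R)^+$. We say that $\VV$ is \emph{of Shimura type} if the image contains a non-empty open subset of this orbit.
\end{definition}

In that case the orbit is a Hermitian symmetric domain, by Griffiths transversality, and a finite cover of~$B$ dominates a Shimura variety for~$H^{ad}$. The natural extension of the hybrid conjecture is thus the following.

\begin{conjecture}\label{conj}
Let $f:\cX\to B$ be a smooth projective family over an irreducible complex variety. If $h^k(\cX_b)$ is hybrid for a Zariski dense set of $b\in B(\C)$, then $R^kf_*\Q$ is of Shimura type.
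\end{conjecture}

We call $\cE$ \emph{admissible} if it satisfies one of the following conditions.
\begin{itemize}
\item[(S)] Some prime number splits completely in every member of~$\cE$.
\item[(Z)] There is $\beta<1$ such that, for every $L\in\cE$, the Dedekind zeta function $\zeta_L$ has no zero with real part greater than~$\beta$.
\end{itemize}
Here is our main theorem.

\begin{theorem}\label{thm:main}
Let $B$ be an irreducible complex variety, $a:\cA\to B$ an abelian scheme, $f:\cX\to B$ a smooth projective family and $k\geq0$. Let $\cE$ be admissible. Assume that the set
\[
\Sigma=\{b\in B(\C)\mid h^1(\cA_b)\text{ is hybrid and }h^k(\cX_b)\text{ is $\cE$-hybrid}\}
\]
is Zariski dense in~$B$. Then $\VV=R^1a_*\Q\oplus R^kf_*\Q$ is of Shimura type.
\end{theorem}

There is no condition on~$A_0$, on the CM fields which occur in~$\cA_b$, on the Hodge numbers, or on fields of definition. The case $\cX=B$ gives back the main theorem of~\cite{RY2}, which is not used in the proof (see~\S\ref{sec:recover}). The case $\cA=0$ gives the following.

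\begin{corollary}\label{cor}
The Zariski closure of the set of~$b$ for which $h^k(\cX_b)$ is $\cE$-hybrid is a finite union of subvarieties on which $R^kf_*\Q$ is of Shimura type, in each of the following cases.
\begin{enumerate}
\item[(i)] $\cE$ is the set of Galois fields in which a given prime splits completely.
\item[(ii)] $\cE$ is the set of cyclotomic fields.
\item[(iii)] $\cE$ is the set of all Galois fields, and the Generalised Riemann Hypothesis holds.
\end{enumerate}
\end{corollary}

Thus the smooth surfaces of degree $d\geq5$ in $\mathbb P^3$ whose motive has cyclotomic complex multiplication, as that of the Fermat surface does, are not Zariski dense in their moduli space. For families such as the mirror quintic family we need no condition on the CM fields.

\begin{theorem}\label{thm:CY}
Assume that $B$ is a curve, that $R^3f_*\Q$ has Hodge numbers $(1,1,1,1)$, and that its monodromy is Zariski dense in $Sp(4)$. Then $h^3(\cX_b)$ is hybrid for only finitely many~$b$.
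\end{theorem}

Corollary~\ref{cor}(ii) and Theorem~\ref{thm:CY} use the theorem of the recent preprint~\cite{OA} that no Dirichlet $L$-function vanishes for $\operatorname{Re}s>7/8$. Nothing else depends on it. We do not prove Conjecture~\ref{conj} unconditionally. The only step which needs admissibility is Proposition~\ref{prop:split}, where it supplies small split primes. We also do not treat fibres which are only known to be hybrid as Hodge structures.

The proof follows the Pila--Zannier strategy. The separation of the Galois action into a derived part and a central part is taken from~\cite{RY2}, and the estimates on orbits of lattices are modelled on~\cite{EY,RY1}. The counting is organised differently. We measure the distance from a point to its own Galois conjugates, and not to a fixed base point, so that no isogeny estimate and no Tate property is needed for~$\cX_b$. What remains is a set of points of bounded degree. We treat it by the method of Faltings~\cite{Fa}, with a height in the style of Kato~\cite{Ka} and Koshikawa~\cite{Ko} (see also~\cite{Li}), built from $p$-adic norms like those of~\cite{PST}.

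\subsection*{Summary of the article}
In~\S\ref{sec:reduction} we remove from~$\VV$ the factors of Shimura type. In~\S\ref{sec:counting} we show that few of the remaining periods are isogenous to a given one by an isogeny of small degree. In~\S\ref{sec:galois} we describe the Galois conjugates of a hybrid fibre. We combine these results to bound the orbit of its lattice in~\S\ref{sec:lattices}, and its CM field in~\S\ref{sec:fields}. In~\S\ref{sec:norms} we compare two kinds of $p$-adic norms on the Griffiths bundle, and in~\S\ref{sec:bounded} we deduce a finiteness theorem. The main results are proved in~\S\ref{sec:proof}.

\subsection*{Conventions}
We use the following facts from~\cite{An}. Motives form a semisimple Tannakian category. Hodge classes on abelian varieties are motivated, so $\langle A\rangle$ is the category of representations of the Mumford--Tate group of~$A$. In a smooth projective family, the monodromy invariants of a tensor space form a submotive of each fibre, and parallel transport between these submotives is motivated. Motivated classes are built from algebraic classes and inverses of Lefschetz isomorphisms. They therefore spread out in families, and are compatible with $\Aut(\C)$ and with the complex and $p$-adic comparison isomorphisms.

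The letter~$C$ denotes a positive constant which may change from line to line. It never depends on the point~$b$ or on a varying prime~$p$. A quantity is \emph{bounded} if it is at most~$C$. Discriminants are taken in absolute value.

\section{Reduction to an immersive period map}\label{sec:reduction}
\emph{From here to the end of~\S\ref{sec:bounded} we assume that $\Sigma$ is Zariski dense and that $\VV$ is not of Shimura type. We first isolate the part of~$\VV$ responsible for this.}

We may shrink~$B$ and pass to a finite \'etale cover. So we assume that $B$ is smooth and quasi-projective, and that the monodromy is contained in~$H$ and is trivial modulo~$3$. The group~$H$ is semisimple. Its Lie algebra defines a subvariation $\fh\subseteq\End(\VV)$ of weight zero. Write $\fh=\bigoplus\fh_i$ as a sum of $\Q$-simple ideals. The period map~$\varphi$ takes its values in a corresponding product $\prod D_i$ of homogeneous spaces of positive dimension.

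Call $\fh_i$ \emph{full} if, at a general point, the image of $d\varphi$ contains the tangent space of~$D_i$. Let $\fq$ be the sum of the ideals which are not full. By assumption $\fq\neq0$. Write $\fq=\fq_1\oplus\fq_2$ as a sum of ideals, where $\fq_1$ acts faithfully and $\fq_2$ acts trivially on $R^1a_*\Q$. Let $Q=Q_1\times Q_2$ be the identity component of $\Aut(\fq)$, and let $\Lambda=\fq\cap\End(\VV_\Z)$.

\begin{proposition}\label{prop:reduction}
After replacing~$B$ by a smooth irreducible locally closed subvariety of positive dimension, and $\Sigma$ by a Zariski dense subset of this subvariety, we may assume the following.
\begin{enumerate}
\item[(a)] Each $\fq_b$ is cut out of $\End(\VV_b)$ by a flat motivated projector.
\item[(b)] The monodromy of~$\fq$ is Zariski dense in~$Q$, its period map is an immersion, and none of its $\Q$-simple ideals is full.
\item[(c)] For $b\in\Sigma$, the motive $\fq_b$ is hybrid, and $\fq_{2,b}$ is the Hodge structure of an $\cE$-hybrid motive.
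\end{enumerate}
\end{proposition}

\begin{proof}
By~\cite[Th.~1.1]{BBT} the period map of~$\fq$ is algebraic onto its image. After shrinking~$B$ and taking a Stein factorisation, we obtain a smooth morphism $B\to Y$ which is topologically a fibration with connected fibres. The variation~$\fq$ comes from a variation on~$Y$ with immersive period map.

The connected monodromy group~$N$ of a fibre is normal in~$H$. It acts trivially on~$\fq$. It acts non-trivially on each full ideal, because the period map of such an ideal is not constant on the fibre. Hence $\fh=\Lie N\oplus\fq$. The motivic Galois group of $\VV_b$ preserves the tensor invariants of~$H$ and of~$N$, and so it normalises these reductive groups. Thus $\fq_b$ is a submotive, and the orthogonal projector for the trace form satisfies~(a). As $\fq_b$ is fixed by the monodromy of the fibre, this motive is constant along the fibre.

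Property~(c) holds on~$\Sigma$, since $\fq_{2,b}$ embeds into $\End H^k(\cX_b)$. It therefore holds on every fibre which meets~$\Sigma$. Replace~$B$ by an irreducible locally closed subvariety which is \'etale over~$Y$, and $\Sigma$ by the set of its points on these fibres. The monodromy of~$\fq$ is replaced by a subgroup of finite index, and the local image of its period map is unchanged. This gives~(b).
\end{proof}

From now on $\varphi:\wt B\to D$ denotes the period map of~$\fq$ on the universal cover. The domain~$D$ is an orbit of $Q(\R)^+$, open in a flag variety.

\section{Counting isogenous periods}\label{sec:counting}
\emph{The bounds of this section are geometric. They are uniform in the point whose isogeny class is counted.}

Fix one fibre $(\fq,\Lambda)$. ``Definable'' refers to the structure $\R_{an,\exp}$. By~\cite{BKT} we can cover~$B$ by finitely many simply connected definable open sets~$\Xi_j$, with definable branches $\varphi_j:\Xi_j\to D$ of~$\varphi$, whose Hodge forms lie in finitely many Siegel sets for $GL(\fq)$. For each~$b$ we choose $\Xi_j\ni b$. This identifies $(\fq_b,\Lambda_b)$ with $(\fq,\Lambda)$ and defines $x_b=\varphi_j(b)$. For $g\in GL(\fq\otimes\A_f)$, let $\den(g)$ be the least $n\geq1$ such that $ng$ and $ng^{-1}$ map $\wh\Lambda=\Lambda\otimes\wh\Z$ into itself.

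Call an irreducible analytic germ in~$B$ \emph{algebraic} if its image in~$D$ has the same dimension as the Zariski closure of this image.

\begin{lemma}\label{lem:germs}
There is a dense Zariski open $B^\circ\subseteq B$ which contains no algebraic germ of positive dimension.
\end{lemma}

\begin{proof}
We adapt an argument of Ullmo~\cite{Ul}. Let $O$ be an algebraic germ at~$b$ of maximal dimension, and put $x=x_b$. Let $W$ be the Zariski closure of~$O$ in~$B$. Let $L\leq Q$ be the connected monodromy group of~$W$, based on a branch at~$b$ which contains~$O$. This branch maps into $L(\R)^+x$. As $O$ is algebraic and Zariski dense in~$W$, the Ax--Schanuel theorem~\cite[Th.~1.1]{BT} gives $\dim W\geq\dim L(\R)^+x$. Since $\varphi$ is an immersion, the branch maps onto the germ of $L(\R)^+x$. It is therefore algebraic, and equal to~$O$.

Consider the triples $(j,b,\fa)$, where $b\in\Xi_j$ and $\fa\neq0$ is a real Hodge subalgebra of $\fq_\R$ at $\varphi_j(b)$, with the following properties. The algebra~$\fa$ is generated by its components of type other than $(0,0)$. The germ of its orbit through $\varphi_j(b)$ lies in the image of the germ of~$B$ at~$b$. The dimension of this orbit is maximal for the given~$(j,b)$. These triples form a definable set.

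Such an~$\fa$ is semisimple, and its orbit is open in an orbit of a complex algebraic group. Moreover $\fa$ is determined by the tangent space of its orbit. By the first paragraph, every~$b$ which lies on an algebraic germ of positive dimension occurs in a triple. Also, every~$\fa$ which occurs is an ideal in $(\Lie L)_\R$ for a semisimple $\Q$-subgroup~$L$ with the same orbit. The set of these~$\fa$ is thus countable and definable, hence finite.

For each of them, let $\fa'$ be the smallest rational subalgebra whose real span contains~$\fa$. It is an ideal of $\Lie L$, hence a Hodge substructure at $\varphi_j(b)$. If $\fa'$ is not an ideal of~$\fq$, this confines~$b$ to a proper closed subvariety, by~\cite{CDK}. If it is an ideal, the image of $d\varphi$ at~$b$ contains the tangent space of some~$D_i$. This is again a proper Zariski closed condition, by Proposition~\ref{prop:reduction}(b).
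\end{proof}

Put $\cY=\bigcup_j\varphi_j(\Xi_j\cap B^\circ)$ and
\[
\nu(b,n)=\#\bigl(\cY\cap\{\eta x_b\mid \eta\in\Aut(\fq)(\Q),\ \den(\eta)\leq n\}\bigr).
\]

\begin{theorem}\label{thm:count}\leavevmode
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$ there is $C_\varepsilon$ such that $\nu(b,n)\leq C_\varepsilon n^\varepsilon$ for all $b$ and~$n$.
\item[(b)] There is $C_0$ such that, for every~$n$, the set of~$b$ with $\nu(b,n)>C_0$ is not Zariski dense.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (a)]
An element~$\eta$ counted by $\nu(b,n)$ has determinant~$\pm1$, and relates two Hodge forms in a fixed finite union of Siegel sets. By~\cite[Th.~1.1]{Or2} its height is at most $Cn^C$. Apply~\cite[Cor.~7.2]{HP} to the definable family, with parameter~$x$, of the sets
\[
\{(\eta,\eta x)\mid \eta\in\Aut(\fq)(\R),\ \eta x\in\cY\}.
\]
If (a) fails, we obtain a point~$x$ and a semialgebraic path $\eta_s$ such that $\eta_sx$ is a non-constant path in~$\cY$. After shortening, this path is real analytic and lies in the embedded image of a small open subset of~$B^\circ$. Its complexification lies in the same image, and also in an algebraic curve. This contradicts Lemma~\ref{lem:germs}.
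\end{proof}

\begin{proof}[Proof of (b)]
Let $\mathcal S\subseteq\Aut(\fq)(\R)$ be the definable set of elements which carry the image germ of some~$\varphi_j$, at some point, onto another such germ. Let $Q_c$ be the subgroup of $Q(\R)^+$ which acts trivially on~$D$. We claim that $\mathcal S/Q_c$ is finite.

Otherwise $\mathcal S$ contains a $C^1$ arc $\eta_s$ with $\eta_s^{-1}\dot\eta_s\notin\Lie Q_c$ for all~$s$. By Baire's theorem we may shorten it so that $\eta_s\varphi(O)\subseteq\varphi(O')$ for all~$s$. Here $O$ is an open ball and $O'$ a closed ball in~$\wt B$, near which $\varphi$ is an embedding. The vector field $\eta_s^{-1}\dot\eta_s$ is then tangent to $\varphi(O)$. By analytic continuation, the elements of $\fq_\R$ tangent to $\varphi(O)$ are tangent to~$\varphi$ everywhere. So they form a subspace stable under monodromy, that is, an ideal. Its orbits give algebraic germs of positive dimension at every point of~$B$, contrary to Lemma~\ref{lem:germs}. This proves the claim.

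Consider the triples $(b,b',\eta)$, where $\eta:\fq_b\to\fq_{b'}$ is an isomorphism of Hodge Lie algebras with $\den(\eta)\leq n$. By~\cite{CDK} they form an algebraic variety. It is quasi-finite over the first factor, since $\varphi$ is an immersion. Let $b$ lie outside the images of the components of dimension less than $\dim B$. Then every~$\eta$ counted by $\nu(b,n)$ belongs to~$\mathcal S$. So we can take $C_0=\#(\mathcal S/Q_c)$.
\end{proof}

\section{Galois conjugates of a hybrid fibre}\label{sec:galois}
\emph{In the absence of a canonical model, we use motivated classes to transfer to~$\fq_b$ the Galois action on abelian varieties.}

\subsection{The Galois image of $A_0$}\label{sec:image}
Let $F\subset\C$ be a finitely generated field of definition for $B$, $B^\circ$, $\cA$, $\cX$, $A_0$ and the projector onto~$\fq$. Let $M_0$ be the Mumford--Tate group of~$A_0$. Let $\rho_0$ be the representation of $\Aut(\C/F)$ on $H_1(A_0,\A_f)$. Denote by~$U$ its image, by $U_p$ the $p$-adic projection of~$U$, and by $G_p$ the Zariski closure of~$U_p$. Commutator subgroups are understood to be closed. Put $V_p=[U_p,U_p]$ and $V=\prod V_p$. After a finite extension of~$F$, the following hold.
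\begin{itemize}
\item[(U1)] The group $U$ lies in $M_0(\A_f)$ and has finite index in $\prod U_p$. Each $G_p$ is connected and reductive, and $U_p$ is open in $G_p(\Q_p)$. The maximal tori of the~$G_p$ are all geometrically conjugate in $GL(H_1(A_0))$.
\item[(U2)] For large~$p$, the group $G_p$ extends to a reductive group over~$\Z_p$, the index of $U_p$ in $G_p(\Z_p)$ is bounded, and $V_p$ is the image of $G_p^{sc}(\Z_p)$.
\end{itemize}
Here $G_p^{sc}$ is the simply connected cover of the derived group. Over number fields these are theorems of Deligne, Bogomolov, Faltings, Serre and Wintenberger; see~\cite{Fa,Se} and~\cite[Th.~1 and~2]{Wi}. The general case follows by specialisation. Indeed, every model of~$F$ has a closed point at which $A_0$ keeps its Mumford--Tate group and has a Galois image open in~$U$ (\cite{No,Ca}).

For large~$p$ the group $V_p$ is perfect and is generated by pro-$p$ subgroups. Consequently
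\begin{equation}\label{eq:comm}
\text{if $U'\leq U$ is open of bounded index, then so is $[U',U']\leq V$.}
\end{equation}
We enlarge~$F$ so that $F_0=F\cap\ol\Q$ is Galois over~$\Q$, contains~$i$, and splits $M_0$ and~$Q$.

\subsection{The central torus}\label{sec:torus}
Let $b\in B^\circ$ be such that $\fq_b$ is hybrid. Let $M_b\leq Q$ be its Mumford--Tate group and $Z_b$ the connected centre of~$M_b$. The group $Z_b(\R)$ is compact. Let $\mu\in X_*(Z_b)_\Q$ be the central part of the Hodge cocharacter. Its Galois conjugates span $X_*(Z_b)_\Q$. Let $E$ be the compositum of $F_0$ and the splitting field of~$Z_b$, and put
\[
\Gamma=\Gal(E/F_0),\qquad \Delta=\disc E.
\]
The degree of~$E$ is bounded.

The Mumford--Tate group $\wt M$ of $H_1(A_0)\oplus\fq_b$ has derived group $M_0^{der}$, because $\fq_b$ is hybrid. It thus embeds into $M_0\times\wt M^{ab}$, and $\wt M^{ab}$ is split by the largest CM subfield of~$E$. Let $A_E$ be a product of abelian varieties, one for each CM type of this subfield. Its Mumford--Tate group~$T$ is the Serre torus of the subfield, which maps onto $\wt M^{ab}$. Hence
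\begin{equation}\label{eq:AE}
\fq_b\in\langle A_0\times A_E\rangle.
\end{equation}
Let $\rho_b:M\to M_b$ be the corresponding representation of the Mumford--Tate group $M=M_0\times_{M_0^{ab}}T$ of $A_0\times A_E$. When $\fq_b\in\langle A_0\rangle$ it factors through~$M_0$.

Let $r:\Res_{E/\Q}\mathbb G_m\to T$ be the reflex norm. Define
\[
P=\prod_{\tau\in\Gamma}\Res_{E/\Q}\mathbb G_m,\qquad \pi\bigl((a_\tau)_\tau\bigr)=\prod_\tau\tau(a_\tau)/a_\tau,
\]
and write $P(\Z_p)$ for the maximal compact subgroup of $P(\Q_p)$. The composite of~$r$ with $T\to M_0^{ab}$ factors through the norm to~$F_0$, which kills the image of~$\pi$. So $(1,r\pi)$ maps~$P$ into the centre of~$M$. We put
\[
\psi=\rho_b\circ(1,r\pi):P\to Z_b,\qquad Z=\psi(P).
\]
For $\chi\in X^*(Z_b)_\Q$, put $\Theta_\chi=\sum_\sigma\langle\chi,\sigma\mu\rangle\sigma\in\Q[\Gal(E/\Q)]$. If $\chi$ is integral, the definition of the reflex norm shows that
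\begin{equation}\label{eq:theta}
\text{$\chi\circ\psi$ is given by $\Theta_\chi\cdot(\tau-1)$ on the factor of $P$ indexed by $\tau$.}
\end{equation}
If $\chi$ is a weight of $Z_b$ on~$\fq$, each $\langle\chi,\sigma\mu\rangle$ is an average of Hodge weights. So the exponents in~\eqref{eq:theta} are bounded.

Let $Z_1,Z_2$ be the projections of~$Z$ to $Q_1,Q_2$, and let $L_1,L_2$ be their splitting fields. By~\eqref{eq:theta}, $X_*(Z)_\Q$ is the $\Gamma$-stable complement of the $\Gamma$-invariants in $X_*(Z_b)_\Q$. Hence $E=F_0L_1L_2$.

Now let $b\in\Sigma$. Then $\fq_{2,b}$ comes from $\langle A_0\times A\rangle$, where the Mumford--Tate group of~$A$ is a torus split by a member of~$\cE$. The Galois module $X_*(Z_2)_\Q$ has no $\Gamma$-invariants, whereas $\Gamma$ acts trivially on $X_*(M_0^{ab})$. It is therefore a subquotient of the cocharacter space of that torus. We conclude that
\begin{equation}\label{eq:L2}
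\text{$L_2$ is contained in a member of $\cE$.}
\end{equation}

\subsection{Conjugates}
An element $\sigma\in\Aut(\C/F)$ induces an isomorphism $\sigma_*:\fq_b\otimes\A_f\to\fq_{\sigma b}\otimes\A_f$ which respects the lattices. We say that $g\in M_b(\A_f)$ is \emph{realised} by~$\sigma$ if $\sigma_*=\eta\circ g$ for some isomorphism $\eta:\fq_b\to\fq_{\sigma b}$ of rational Hodge Lie algebras. With the identifications of~\S\ref{sec:counting}, we then have
\begin{equation}\label{eq:eta}
\eta x_b=x_{\sigma b}\in\cY,\qquad \eta g\wh\Lambda=\wh\Lambda,\qquad \den(\eta)=\den(g).
\end{equation}

\begin{proposition}\label{prop:realised}
For all $(v,a)$ in a subgroup of bounded index of $V\times P(\A_f)$, the element $\rho_b(v)\psi(a)$ is realised. If $\fq_b\in\langle A_0\rangle$, every~$\sigma$ realises $\rho_b(\rho_0(\sigma))$.
\end{proposition}

\begin{proof}
Suppose that $\alpha:A_E\to\sigma A_E$ is a quasi-isogeny, and that $\sigma_*=(1,\alpha)\circ m$ on $H_1(A_0\times A_E,\A_f)$ with $m\in M(\A_f)$. By~\eqref{eq:AE}, the motive $\fq_b$ and its bracket are given by Hodge tensors of weight zero on $A_0\times A_E$. Their images under~$\sigma_*$ give $\fq_{\sigma b}$ and its bracket. As $m$ fixes these tensors, $(1,\alpha)$ induces an isomorphism $\eta:\fq_b\to\fq_{\sigma b}$. So $\sigma$ realises $\rho_b(m)$. The same argument without~$A_E$ proves the last assertion.

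Write $G_F$ for the absolute Galois group. Consider the pairs $(\rho_0(\sigma),a)$, where $a\in P(\A_f)$ and where $\sigma\in G_{FE}\cap[G_F,G_F]$ acts on $E^{ab}$ as the Artin symbol of~$\pi(a)$. They form a subgroup of $V\times P(\A_f)$. By the main theorem of complex multiplication, with the appropriate sign for the Artin map, the first paragraph applies to such a~$\sigma$ with $m=(\rho_0(\sigma),r\pi(a))$.

The Artin symbol of $\pi(a)$ is trivial on $F_0^{ab}$, and $[G_F,G_F]$ maps onto $[G_{F_0},G_{F_0}]$. So our subgroup projects onto $P(\A_f)$. It contains $\rho_0([G_{FE},G_{FE}])\times1$, and its index is thus bounded by~\eqref{eq:comm}.
\end{proof}

Let $\Cl(Z)=Z(\A_f)/Z(\Q)Z_{max}$, where $Z_{max}$ is the maximal compact subgroup.

\begin{lemma}\label{lem:distinct}
Let $g_1,\dots,g_m$ be realised elements with $\den(g_i)\leq n$. Then $\nu(b,n)\geq m/C$ in each of the following cases.
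\begin{enumerate}
\item[(a)] The $g_i$ lie in a compact subgroup $\cG\leq M_b(\A_f)$ and the lattices $g_i\wh\Lambda$ are distinct.
\item[(b)] The $g_i$ lie in $\cG=Z(\A_f)$ and their classes in $\Cl(Z)$ are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the set of automorphisms~$\gamma$ of the Hodge Lie algebra $\fq_b$ with $\gamma\wh\Lambda\in\cG\wh\Lambda$. These commute with~$M_b$, so $J$ is a group. It preserves the Hodge form. If $g_i$ and $g_j$ give the same point of~$\cY$ in~\eqref{eq:eta}, then $g_i\wh\Lambda=\gamma g_j\wh\Lambda$ for some $\gamma\in J$.

In case~(a) the orbit $\cG\wh\Lambda$ is finite. So $J$ is finite, and its order is bounded by Minkowski's theorem.

In case~(b) it suffices to bound $J/Z(\Q)$. The exponents in~\eqref{eq:theta} being bounded, $Z$ lies in one of finitely many geometric conjugacy classes of tori in $GL(\fq)$. It is thus the pointwise stabiliser of its invariants in a tensor space of bounded dimension. The group $J/Z(\Q)$ acts faithfully on these invariants, and preserves their integral lattice and a positive definite form. Minkowski's theorem applies again.
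\end{proof}

\section{Bounds on orbits of lattices}\label{sec:lattices}
\emph{We show that the diameter of an adelic orbit is at most a power of its cardinality. Theorem~\ref{thm:count} then forces the orbit to be bounded.}

We keep the notation of~\S\ref{sec:torus}, and treat two cases together:
\begin{itemize}
\item[(I)] $\cG_p=\rho_b(V_p)\,\psi(P(\Z_p))$;
\item[(II)] $\fq_b\in\langle A_0\rangle$ and $\cG_p=\rho_b(U_p)$.
\end{itemize}
Let $N_p$ be the cardinality of the orbit of $\Lambda_p=\Lambda\otimes\Z_p$ under~$\cG_p$. Let $\|\cdot\|$ be the operator norm defined by~$\Lambda_p$.

\begin{theorem}\label{thm:lattice}
In both cases $\prod_pN_p$ is bounded. Moreover, for $a\in P(\Q_p)$,
\begin{equation}\label{eq:psi}
\|\psi(a)\|\leq p^C\max_\chi|\chi(\psi(a))|_p,
\end{equation}
where $\chi$ ranges over the weights of~$Z$ on~$\fq$.
\end{theorem}

\begin{lemma}\label{lem:local}\leavevmode
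\begin{enumerate}
\item[(a)] Either $N_p=1$ or $N_p\geq p/C$.
\item[(b)] We have $\|g\|\leq(pN_p)^C$ for $g\in\cG_p$. In case {\rm(I)}, the inequality~\eqref{eq:psi} holds with $(pN_p)^C$ in place of~$p^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The restriction of $\rho_b$ to $M_0^{der}$ has dimension $d=\dim\fq$, so it belongs to a finite set of isomorphism classes. In case~(II) the same holds for the representation of~$M_0$, since its central characters are bounded by the Hodge weights.

For large~$p$ we have, in both cases,
\begin{equation}\label{eq:shape}
\cG_p=\rho_b(V_p)\,\psi_p(J).
\end{equation}
Here $J$ has bounded index in $O^\times$, the ring~$O$ is the maximal order of an \'etale $\Q_p$-algebra of bounded degree, and $\psi_p$ is an algebraic representation whose weights are monomials with bounded exponents in the embeddings of~$O$. In case~(I) this holds for all~$p$, with $\psi_p=\psi$. In case~(II), take a maximal torus $T_p$ of $G_p$ over~$\Z_p$. By Lang's theorem $G_p(\Z_p)=V_pT_p(\Z_p)$, and $T_p(\Z_p)$ consists of norms from the unramified splitting field. A basis of $X_*(T_p)$ with bounded weights, which exists by~(U1), then defines~$\psi_p$.

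(a) We may assume that $p$ is large and that $N_p/p$ is smaller than a suitable constant. Every pro-$p$ subgroup of $\cG_p$ then fixes~$\Lambda_p$. Hence so do $\rho_b(V_p)$ and the image of the principal units of~$O$. Let $\zeta$ generate the group of roots of unity of order prime to~$p$ in one factor of~$O$, and let $p^e-1$ be its order. Some $\psi_p(\zeta)^m$ with $1\leq m\leq CN_p$ fixes~$\Lambda_p$. The eigenvalues of $\psi_p(\zeta)$ are of the form $\zeta^{\sum_{i<e}a_ip^i}$ with $|a_i|\leq C$. If two of them have the same $m$-th power, then
\[
\sum_{i<e} m(a_i-a_i')p^i\equiv0\pmod{p^e-1},\qquad |m(a_i-a_i')|\leq p-2.
\]
This forces $a_i=a_i'$ for all~$i$. Distinct roots of unity of order prime to~$p$ differ by units. By interpolation, $\psi_p(\zeta)$ is therefore a polynomial in $\psi_p(\zeta)^m$ with integral coefficients, and it fixes~$\Lambda_p$. Thus $N_p=1$.

(b) Let $X\in\End(\fq\otimes\Q_p)$ have integral eigenvalues, and assume that $u=\exp(p^2X)$ lies in~$\cG_p$. Some $u^m$ with $1\leq m\leq N_p$ fixes~$\Lambda_p$. By the Cayley--Hamilton theorem, $\|(u^m-1)^j\|\leq p^{-2\lfloor j/d\rfloor}$. Hence $\|\log u^m\|\leq C$, and
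\begin{equation}\label{eq:lie}
\|X\|\leq Cp^2N_p.
\end{equation}

For large~$p$, this applies to the image of the Lie algebra of $G_p^{sc}$ over~$\Z_p$. Over an unramified splitting extension, each integral point of $G_p^{sc}$ is a product of a bounded number of exponentials of integral root vectors. This gives the bound on $\rho_b(V_p)$.

For each remaining prime, the compact groups $V_p$ and $U_p$ are open in the $\Q_p$-points of connected groups. Their images lie in the associative algebras generated by the images of their Lie algebras. As only finitely many representations occur, \eqref{eq:lie} gives the bound on $\rho_b(V_p)$ and, in case~(II), on $\rho_b(U_p)$.

It remains to treat $\psi_p$ in~\eqref{eq:shape}. For $y\in O$, a bounded multiple of $d\psi_p(y)$ satisfies~\eqref{eq:lie}. Let $\chi\neq\chi'$ be two weights. The discriminant of~$O$ divides~$p^C$, so there is $y\in O$ with $|d\chi(y)-d\chi'(y)|_p\geq p^{-C}$. The projector onto the weight space of~$\chi$ is a product of operators
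\[
\frac{d\psi_p(y)-d\chi'(y)}{d\chi(y)-d\chi'(y)},
\]
one for each~$\chi'$. Its norm is thus at most $(pN_p)^C$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
The group $\cG=\prod\cG_p$ is compact, so $N=\prod N_p$ is finite. By Lemma~\ref{lem:local}(a) we have $p\leq N_p^C$ whenever $N_p>1$. By~(b), all elements of $\cG$ thus satisfy $\den(g)\leq N^C$. By Proposition~\ref{prop:realised} and~(U1), a subgroup of bounded index in~$\cG$ consists of realised elements. Lemma~\ref{lem:distinct}(a) and Theorem~\ref{thm:count}(a) give
\[
N/C\leq\nu(b,N^C)\leq CN^{1/2}.
\]
So $N$ is bounded, and Lemma~\ref{lem:local}(b) gives~\eqref{eq:psi}.
\end{proof}

\section{Bounds on the CM field}\label{sec:fields}
\emph{We now let class groups act. On~$Q_2$ we use small split primes, and on~$Q_1$ we use Tsimerman's lower bound for Galois orbits.}

\begin{theorem}\label{thm:field}
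If $\cE$ is admissible, then $\Delta$ is bounded on a Zariski dense subset of $\Sigma\cap B^\circ$.
\end{theorem}

\subsection{Split primes}
The use of small split primes goes back to Edixhoven~\cite{Ed}. We separate their classes in the manner of~\cite{EV}.

\begin{proposition}\label{prop:split}
Consider points~$b$ for which $L_2$ is contained in a member of a given admissible set. Then $\Delta_2=\disc L_2$ is bounded outside a proper closed subvariety of~$B$.
\end{proposition}

\begin{proof}
Let $p$ split completely in~$L_2$. Choose a place $\mathfrak P\mid p$ of~$E$ and a uniformiser~$\varpi$ at~$\mathfrak P$. Let $a_p\in P(\Q_p)$ have all its components equal to~$\varpi^c$. By Proposition~\ref{prop:realised} we can fix $c\geq1$, independently of $b$ and~$p$, so that all powers of $z_p=\psi(a_p)$ are realised. By~\eqref{eq:psi}, $\den(z_p^j)\leq p^{C|j|}$.

Put $\mu'=\sum_{\tau\in\Gamma}(\tau-1)\mu$. Its conjugates span $X_*(Z)_\Q$. The decomposition group of~$\mathfrak P$ acts trivially on $X^*(Z_2)$. By~\eqref{eq:theta}, the valuation of $\chi(z_p)$ at~$\mathfrak P$ is therefore a non-zero multiple of $\langle\chi,\mu'\rangle$, for every $\chi\in X^*(Z_2)$.

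Let $z=z_p^j$ with $j\geq1$, or let $z=z_pz_q^{-1}$ for another split prime~$q$. Put $n=p^j$ or $n=pq$ accordingly. We claim that
\begin{equation}\label{eq:separate}
\text{if $z$ is trivial in $\Cl(Z)$, then $\Delta_2\leq n^C$.}
\end{equation}
Indeed, the image of~$z$ in $Z_2(\A_f)$ then agrees with some $\gamma\in Z_2(\Q)$ up to the maximal compact subgroup. If a character~$\chi$ of~$Z_2$ kills~$\gamma$, so do its conjugates. They are then all orthogonal to~$\mu'$, whence $\chi=0$. So distinct characters take distinct values at~$\gamma$, and the eigenvalues of~$\gamma$ generate~$L_2$. These eigenvalues have absolute value~$1$ at all infinite places and denominators at most~$n^C$. This proves~\eqref{eq:separate}.

Assume~(S), for the prime~$p$. Fix $m>CC_0$, with the constants of Lemma~\ref{lem:distinct} and Theorem~\ref{thm:count}(b). If $\Delta_2$ is large enough, the classes of $z_p,\dots,z_p^m$ are distinct by~\eqref{eq:separate}. Then $\nu(b,p^{Cm})>C_0$, and $b$ lies in a fixed proper closed subvariety.

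Assume~(Z), with $\beta\geq1/2$. By the Aramata--Brauer theorem, $\zeta_{L_2}$ divides the zeta function of any Galois field containing~$L_2$. So it has no zero with real part greater than~$\beta$. The explicit formula then gives the prime ideal theorem for~$L_2$ with error term $O(x^\beta\log^2(x\Delta_2))$. Take $x=\Delta_2^\delta$, with a small fixed $\delta>0$. If $\Delta_2$ is large, at least $x^{1/2}$ primes $p\leq x$ split completely in~$L_2$. By~\eqref{eq:separate} the classes of the~$z_p$ are distinct. Hence $x^{1/2}/C\leq\nu(b,x^C)\leq Cx^{1/4}$, and $\Delta_2$ is bounded.
\end{proof}

\subsection{CM types}
By a \emph{CM type} we mean a subset $\Phi\subset\Gal(E/\Q)$ which is exchanged with its complement by every conjugate of complex conjugation. It is lifted from a primitive CM type on the fixed field $E_\Phi$ of $\{\sigma\mid\Phi\sigma=\Phi\}$.

\begin{lemma}\label{lem:type}
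Let $\chi\in X^*(Z_b)_\Q$ be such that $(\tau-1)\chi$ is integral for all $\tau\in\Gamma$. Let $\xi\in\Z[\Gal(E/\Q)]$. Assume that the function $\sigma\mapsto\langle\sigma\chi,\xi\mu\rangle$ differs from the indicator function of a CM type~$\Phi$ by a function of $\sigma|_{F_0}$. Then $\disc E_\Phi\leq C_\varepsilon\Delta^\varepsilon$ for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
Put $\Theta=\sum_{\sigma\in\Phi}\sigma^{-1}$. Take an abelian variety of the given primitive type, with complex multiplication by the maximal order of~$E_\Phi$. By~\cite[Th.~4.2]{Ts} it has at least $(\disc E_\Phi)^\delta/C$ conjugates, where $\delta>0$ depends only on the dimension. Its conjugates over~$E$ are its twists by ideals of $E_\Phi$ whose extensions to~$E$ have the form $\Theta\mathfrak b$. The kernel of $\Cl(E_\Phi)\to\Cl(E)$ embeds into $H^1(\Gal(E/E_\Phi),O_E^\times)$, so it is bounded. Hence
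\[
\#\,\Theta\Cl(E)\geq(\disc E_\Phi)^\delta/C.
\]
Let $I$ be the two-sided ideal of $\Z[\Gal(E/\Q)]$ generated by the $\tau-1$, for $\tau\in\Gamma$. As $\Gamma$ is normal, these elements also generate it as a right ideal. By genus theory over the fixed field~$F_0$, the groups $\Cl(E)^\Gamma$ and $\Cl(E)/I\Cl(E)$ have order at most $C^{1+\omega}$, where $\omega$ is the number of primes dividing~$\Delta$. The group
\[
\bigl\{\bigl((\tau'-1)\Theta x\bigr)_{\tau'\in\Gamma}\ \big|\ x\in I\Cl(E)\bigr\}
\]
thus has at least $(\disc E_\Phi)^\delta\Delta^{-\varepsilon}/C_\varepsilon$ elements.

Let $\xi^*$ be the image of~$\xi$ under $\sigma\mapsto\sigma^{-1}$. The hypothesis gives $(\tau'-1)\Theta=(\tau'-1)\Theta_\chi\xi^*=\Theta_{(\tau'-1)\chi}\xi^*$. By~\eqref{eq:theta}, the group above is therefore contained in the image of
\[
P(\A_f)\xrightarrow{\ \psi\ }\Cl(Z)\xrightarrow{((\tau'-1)\chi)_{\tau'}}\prod_{\tau'\in\Gamma}\Cl(E).
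\]
So the image of $P(\A_f)$ in $\Cl(Z)$ is at least as large.

By Minkowski's bound, each class in this image is that of some $\psi(a)$, where the components of~$a$ generate integral ideals of norm at most $\Delta^{1/2}$ and equal~$1$ at all other places. By~\eqref{eq:psi}, $\den\psi(a)\leq\Delta^C$. A proportion $1/C$ of these representatives~$a$ lie in a single coset of the subgroup of Proposition~\ref{prop:realised}. Dividing them by one of their number, we obtain realised elements. Lemma~\ref{lem:distinct}(b) and Theorem~\ref{thm:count}(a) give $(\disc E_\Phi)^\delta\Delta^{-\varepsilon}\leq C_\varepsilon\Delta^\varepsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:field}}\label{sec:fieldproof}
By~\eqref{eq:L2} and Proposition~\ref{prop:split}, we may assume that $\Delta_2$ is bounded.

Let $W$ be an irreducible constituent of $H^1(\cA_b,\ol\Q)$ under~$\fq_1$. Its conjugates $\sigma W$ are constituents as well. The Hodge grading of $H^1(\cA_b)$ is the sum of the Hodge cocharacter of~$\fq_b$ and of an operator which commutes with~$\fq$. Hence that cocharacter has, on each~$\sigma W$, either one weight or two weights which differ by~$1$.

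Let $W'\otimes\chi$ be an irreducible constituent of~$W$ under $\Lie M_b$. Here $\chi\in X^*(Z_b)_\Q$, and we regard $W'$ as a representation of $\Lie M_0^{der}$. The isomorphism classes of $\sigma W$ and $\sigma W'$ depend only on $\sigma|_{F_0}$. In particular, for $\tau\in\Gamma$, the character $(\tau-1)\chi$ occurs in the representation $W\otimes W^\vee$ of~$Q$, and so it is integral.

Write $\operatorname{mid}$ for the mean of the largest and the smallest Hodge weight. For $W'$ we use the semisimple part of the Hodge cocharacter of~$A_0$. Since $\sigma W'\otimes\sigma\chi$ occurs in~$\sigma W$, the function
\[
\theta(\sigma)=\langle\sigma\chi,\mu\rangle+\operatorname{mid}(\sigma W')-\operatorname{mid}(\sigma W)
\]
equals $\pm1/2$ if $\sigma W$ has two weights and $\sigma W'$ has one, and equals~$0$ otherwise. So its vanishing depends only on $\sigma|_{F_0}$. The groups $Q_\R$ and $M_{0,\R}^{der}$ are inner forms of compact groups, and $Z_b(\R)$ is compact. Hence every conjugate of complex conjugation dualises $\sigma W$, $\sigma W'$ and $\sigma\chi$, and changes the sign of~$\theta$. Therefore
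\[
\Phi=\{\sigma\mid\theta(\sigma)=1/2\}\cup\{\sigma\mid\theta(\sigma)=0,\ \sigma(i)=i\}
\]
is a CM type, and Lemma~\ref{lem:type} applies with $\xi=1$.

If $\tau\in\Gamma$ fixes $E_\Phi$, then $\tau\chi-\chi$ is orthogonal to all conjugates of~$\mu$, and so $\tau\chi=\chi$. As $\fq_1$ acts faithfully on $H^1(\cA_b)$, the restrictions of the characters~$\chi$ span $X^*(Z_1)_\Q$. Thus $E=F_0L_1L_2$ is generated by $F_0$, by $L_2$ and by a bounded number of fields~$E_\Phi$. Taking $\varepsilon$ small in Lemma~\ref{lem:type}, we get $\Delta\leq C\Delta^{1/2}$. \qed

\section{Hodge--Tate norms}\label{sec:norms}
\emph{We compare the norms defined on the Griffiths bundle by \'etale lattices with those of an integral model. The comparison has to hold near the boundary, and with an error which is small for large primes.}

Let $K$ be a number field and $\cB$ a smooth variety over~$K$, carrying smooth projective families. Let $\fq$ be cut out of the endomorphisms of their cohomology by a flat motivated projector, and assume that it has weight zero. Let $\ol\cB$ be a smooth projective compactification with normal crossings boundary, along which the monodromy of~$\fq$ is unipotent. Let $\partial$ be the union of the boundary components with non-trivial monodromy, and put $\cB'=\ol\cB\smallsetminus\partial$.

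All realisations of~$\fq$ extend to~$\cB'$, and by a theorem of Griffiths the period map of~$\cB'$ is proper. Let $\cV$ be the canonical extension to~$\ol\cB$ of the de Rham realisation. The Griffiths bundle is, up to torsion,
\[
\lambda=\bigotimes_i(\det\gr^i\cV)^{\otimes i}.
\]
A projective model of $(\ol\cB,\lambda)$ over~$O_K$ defines a norm $\|\cdot\|_\tau$ on $\lambda_y$, for each $y\in\cB'(\ol\Q)$ and each embedding $\tau:\ol\Q\to\C_p$. On the other hand we have the Hodge--Tate decomposition
\begin{equation}\label{eq:HT}
\bigoplus_i\gr^i\cV_y\otimes_\tau\C_p(-i)\simeq\Lambda_{y,p}\otimes\C_p.
\end{equation}
Filter the right-hand side by the sums of the terms of index at most~$i$. Give each graded piece the subquotient norm defined by the lattice $\Lambda_{y,p}$, and give norm~$1$ to a generator of $\Z_p(1)$. We obtain a second norm $\|\cdot\|_\tau^{HT}$ on~$\lambda_y$.

\begin{proposition}\label{prop:norms}
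For all $p$, $\tau$, $y\in\cB'(\ol\Q)$ and non-zero $s\in\lambda_y$,
\[
\bigl|\log\|s\|_\tau^{HT}-\log\|s\|_\tau\bigr|\leq C\,\frac{\log p}p.
\]
\end{proposition}

\begin{proof}
We work over the closure of $\tau(K)$, and use the following results of~\cite{Sc}, \cite{LZ} and~\cite[\S2.3, Th.~3.2.7 and~3.2.12, \S3.4]{DLLZ}. The local system $\Lambda_p$ on~$\cB'$ is de Rham, and its logarithmic de Rham module is~$\cV$. Since the monodromy is unipotent, the comparison map
\[
\cV\otimes\mathcal O\mathbb B_{dR,\log}\to\Lambda_p\otimes\mathcal O\mathbb B_{dR,\log}
\]
is a filtered horizontal isomorphism. It specialises to the usual one at points of~$\cB'$.

Let $\Omega$ be an affinoid with \'etale coordinates~$z_j$, each of which is invertible or defines a component of~$\partial$. Let $\wt\Omega$ be the cover obtained by extending scalars to~$\C_p$, adjoining all roots of the~$z_j$ and trivialising~$\Lambda_p$. Let $t$ be Fontaine's period. On~$\wt\Omega$ we have
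\[
\gr^0\mathcal O\mathbb B_{dR,\log}=\wh{\mathcal O}[w_1,w_2,\dots],\qquad w_j=t^{-1}\log\bigl(z_j/[z_j^\flat]\bigr).
\]
Choose bases of the $\gr^i\cV$ on~$\Omega$, and multiply them by~$t^{-i}$. In degree zero, the comparison map becomes an invertible matrix $\Pi(w)$ over $\wh{\mathcal O}(\wt\Omega)[w]$. By horizontality,
\begin{equation}\label{eq:exp}
\Pi(w)=\Pi(0)\exp\Bigl(\sum_jw_j\theta_j\Bigr),
\end{equation}
where $\theta_j:\gr^i\cV\to\gr^{i-1}\cV$ is the Higgs field along $z_j\partial/\partial z_j$.

The isomorphism~\eqref{eq:HT} is obtained by evaluating $\Pi$ at a point of~$\wt\Omega$ above~$y$, and at some value of~$w$ which depends on this point. The exponential in~\eqref{eq:exp} preserves our filtration and acts trivially on its graded pieces. So the subquotient norms can be computed from~$\Pi(0)$. It is thus enough to bound the entries of $\Pi(0)^{\pm1}$ on~$\wt\Omega$.

For a given~$p$, these entries are bounded functions, and finitely many~$\Omega$ cover $\ol\cB$. This settles any finite set of primes.

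Now let $p$ be large. Then $p$ is unramified in~$K$, and the model of~$\ol\cB$ is smooth with relative normal crossings boundary. Over the interior, the families are smooth with locally free Hodge cohomology. The projector, the $\gr^i\cV$ and the Higgs field are defined integrally. We take for~$\Omega$ the generic fibres of affine formal opens, with integral coordinates and bases.

Call $y\in\Omega$ \emph{good} if it reduces into the interior and if the $z_j(y)$ are roots of unity of order prime to~$p$. Such a point is unramified, and the fibres at~$y$ have good reduction. By~\cite[Th.~14.3 and~14.6]{BMS}, the comparison map sends the integral $\Fil^i$ of their de Rham cohomology into the integral \'etale cohomology tensored with $\Fil^iA_{cris}$. For $i<p$, the module $\gr^iA_{cris}$ is generated over $O_{\C_p}$ by $t^i/(\zeta_p-1)^i$. So the Hodge--Tate isomorphism of the fibres has norm at most~$p^{C/p}$. By Poincar\'e duality, so has its inverse. The same bounds follow for~\eqref{eq:HT}. Above a good point the~$w_j$ take values in~$\Z_p$, so the exponential in~\eqref{eq:exp} and its inverse are integral. Hence the entries of $\Pi(0)^{\pm1}$ are at most $p^{C/p}$ above every good point.

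This bound extends to all of~$\wt\Omega$. Indeed, an element of $\wh{\mathcal O}(\wt\Omega)$ is a uniform limit of functions~$g$ on finite covers of $\Omega_{\C_p}$. The maximum of $|g|$ above~$y$ is $\max_l|c_l(y)|^{1/l}$, where the~$c_l$ are the coefficients of the characteristic polynomial of~$g$. Each $|c_l|$ attains its supremum at every point which reduces into a certain non-empty open subset of the special fibre. The reductions of the good points are Zariski dense, and this concludes the proof.
\end{proof}

For $\tau:\ol\Q\to\C$, let $\|\cdot\|_\tau$ be the Hodge norm on~$\lambda_y$. It gives norm~$1$ to $\omega\otimes\ol\omega^{-1}$ for every non-zero $\omega\in\det\gr^i$. So it depends only on the real Hodge structure, and not on the polarisation. We define the height
\[
h(y)=-\sum_{p\leq\infty}\operatorname{avg}_{\tau\mid p}\log\|s\|_\tau\qquad(s\in\lambda_y,\ s\neq0).
\]
The average is taken over the embeddings into $\C_p$, or into~$\C$, of a field of definition of $(y,s)$.

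\begin{lemma}\label{lem:northcott}
Points of $\cB'(\ol\Q)$ of bounded degree and bounded height have only finitely many images under the period map.
\end{lemma}

\begin{proof}
By~\cite[Th.~1.1 and \S6]{BBT}, the period image is immersed into a projective space by sections of some $\lambda^m$ which vanish along~$\partial$. A $K$-basis $(s_l)$ of $H^0(\ol\cB,\lambda^m(-\partial))$ thus defines a morphism $\iota:\cB'\to\mathbb P^n$ which separates points with distinct periods. The norms $\|s_l\|_\tau$ are bounded for each~$p$, and are at most~$1$ for almost all~$p$. At infinity this holds because the Hodge norm has logarithmic growth along~$\partial$. The Weil height of $\iota(y)$ is therefore at most $mh(y)+C$, and Northcott's theorem applies.
\end{proof}

\section{Fibres generated by one abelian variety}\label{sec:bounded}
\emph{We return to the variety~$B$ of~\S\ref{sec:reduction}. The following theorem takes the place of Faltings's finiteness theorem for isogeny classes.}

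\begin{theorem}\label{thm:fixed}
The set of $b\in B^\circ$ with $\fq_b\in\langle A_0\rangle$ is not Zariski dense.
\end{theorem}

We suppose that it is dense. Only finitely many representations of~$M_0$ occur. Passing to a dense subset, we may fix a point~$b_0$ and isomorphisms of motives
\[
j_b:\fm:=\fq_{b_0}\to\fq_b.
\]
They need not respect the brackets. Through~$j_b$ we regard $\Lambda_b$ as a lattice in~$\fm$. By Theorem~\ref{thm:lattice}, case~(II), its orbit under $\prod U_p$ is bounded.

\subsection{The degree is bounded}
By Proposition~\ref{prop:realised}, the polarised Hodge lattice $(\fq_{\sigma b},\Lambda_{\sigma b})$ is isomorphic to $(\fq_b,\rho_0(\sigma)\Lambda_b)$. The map which sends~$b$ to the class of its polarised Hodge lattice is definable and has discrete fibres. These fibres are therefore finite, of bounded size. So $b$ has a bounded number of conjugates, and it is algebraic of bounded degree over~$F$.

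We enlarge~$F$ so that $b_0$, and the description of~$\fm$ in terms of~$A_0$, are defined over it. The Galois group of $F(b)$ acts on the $\Q$-vector space $\Hom(\fm,\fq_b)$ through a finite group, whose order is bounded by Minkowski's theorem. Hence $b$ and $j_b$ are defined over an extension $F_b/F$ of bounded degree.

\subsection{Specialisation}
Write $F=K(\cT)$, where $K$ is a number field and $\cT$ is smooth and geometrically connected. After enlarging~$F$ and shrinking~$B$, our data spread out to a variety $\cB\to\cT$ as in~\S\ref{sec:norms}. The local monodromy is unipotent because it is trivial modulo~$3$. We may assume that $A_0$ extends to an abelian scheme on~$\cT$, and $b_0$ to a section of~$\cB$. As in~\S\ref{sec:image}, fix a point $t\in\cT(\ol\Q)$ at which the Mumford--Tate group of~$A_0$ is~$M_0$ and the Galois image is open in~$U$. Put $y_0=b_0(t)$, and identify the Betti and \'etale realisations of $\fq_{y_0}$ with those of~$\fm$.

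If $F=K$, put $y_b=b$. Otherwise, choose a $K$-curve in~$\cT$ through~$t$ which meets the open set above which $b$ and $j_b$ spread out. Take the normalisation of a component of its inverse image in the normalisation of~$\cT$ in~$F_b$, and a point~$c$ of this curve above~$t$. The degree of~$c$ is bounded. The point~$b$ defines a map from the curve to~$\ol\cB$, and we let $y_b$ be the image of~$c$. The pull-back of~$\fq$ is isomorphic to a variation which extends across~$c$. By properness of the period map, $y_b\in\cB'$.

A flat isomorphism between local systems or connections which are regular at~$c$ extends across~$c$. By continuity it remains compatible with the filtrations and the comparison isomorphisms. So $j_b$ specialises to an isomorphism $\fq_{y_0}\to\fq_{y_b}$ of all realisations, defined over a number field $K_b$ of bounded degree. The lattice at~$y_b$ corresponds to a lattice in the $U$-orbit of~$\Lambda_b$.

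Suppose that $y_b$ and $y_{b'}$ have the same period. The resulting isomorphism of polarised Hodge lattices commutes with~$M_0$, by the choice of~$t$. So the polarised Hodge lattice at~$b'$ is isomorphic to that at a conjugate of~$b$. For a given~$b$ this leaves finitely many~$b'$. By Lemma~\ref{lem:northcott}, we reach a contradiction once we show that $h(y_b)$ is bounded.

\subsection{The height is bounded}
Fix a non-zero $s\in\lambda_{y_0}$, which we may assume defined over every~$K_b$. Put
\[
\ell_p=\operatorname{avg}_{\tau\mid p}\bigl(\log\|j_bs\|_\tau-\log\|s\|_\tau\bigr),
\]
so that $h(y_b)=h(y_0)-\sum_{p\leq\infty}\ell_p$. Define $\ell_p^{HT}$ in the same way with the Hodge--Tate norms. We have $\ell_\infty=0$, since the archimedean norms do not depend on the polarisation.

The number $\ell_p^{HT}$ measures the effect of changing the lattice in the fixed Galois representation $\fm_p$ at~$y_0$. We claim that there is no effect if the lattice is moved by an automorphism~$u$ of $\fm_p$ which commutes with~$G_p$. Decompose $\fm_p\otimes\ol\Q_p=\bigoplus W_l\otimes N_l$, with distinct irreducible representations $W_l$ of~$G_p$, and write $u=\bigoplus1\otimes u_l$. At the embedding~$\tau$, the element~$u$ acts on $\lambda_{y_0}\otimes_\tau\C_p$ by
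\[
\prod_l\det(u_l)^{n_{l,\tau}},
\]
where $n_{l,\tau}$ is the Hodge--Tate weight of $\det W_l$ at~$\tau$. The Galois character $\det W_l$ is Hodge--Tate, so it comes from an algebraic Hecke character. By the Weil bounds for the specialisation of~$A_0$, its weight is zero. Hence $\operatorname{avg}_\tau n_{l,\tau}=0$, which proves the claim.

Let $R_p$ be the semisimple algebra generated by~$U_p$ in $\End(\fm_p)$. As $G_p$ is connected, every open subgroup of~$U_p$ generates the same algebra. Any two lattices in~$\fm_p$ which are stable under a given maximal order of~$R_p$ are isomorphic as modules. They thus differ by an automorphism~$u$ as above.

For a given~$p$, all our lattices are stable under one open subgroup of~$U_p$. So they are contained, with index bounded in terms of~$p$, in lattices stable under one maximal order. Hence $|\ell_p^{HT}|$ is bounded independently of~$b$. By Proposition~\ref{prop:norms}, so is $|\ell_p|$.

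Let $p$ be large. By Lemma~\ref{lem:local}(a) and Theorem~\ref{thm:lattice}, our lattices are stable under~$U_p$. The highest weights of the~$W_l$ are bounded. By~(U2) and Steinberg's restriction theorem, their reductions are thus absolutely irreducible under~$V_p$. They are pairwise non-isomorphic under~$U_p$. Indeed, two which are isomorphic under~$V_p$ differ by a character of~$G_p$ with bounded exponents, and this character is non-trivial modulo~$p$ on~$U_p$ by the congruence in the proof of Lemma~\ref{lem:local}(a). By Burnside's theorem and Nakayama's lemma, $U_p$ generates a maximal order of~$R_p$. Hence $\ell_p^{HT}=0$, and Proposition~\ref{prop:norms} gives
\[
|\ell_p|\leq C\,\frac{\log p}p.
\]
These bounds are not summable. However, the model norms come from fractional ideals of~$K_b$, so $\ell_p$ is an integral multiple of $(\log p)/[K_b:\Q]$. The degree of $K_b$ being bounded, we get $\ell_p=0$ for all $p\geq C$.

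Thus $h(y_b)$ is bounded, and Theorem~\ref{thm:fixed} is proved. \qed

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}
Suppose that $\VV$ is not of Shimura type, and apply Proposition~\ref{prop:reduction}. By Theorem~\ref{thm:field} and Hermite's theorem, the field~$E$ is constant on a Zariski dense subset of $\Sigma\cap B^\circ$. By~\eqref{eq:AE}, we have $\fq_b\in\langle A_0\times A_E\rangle$ on this subset. This contradicts Theorem~\ref{thm:fixed}, applied to $A_0\times A_E$ in place of~$A_0$. \qed

\subsection{Proof of Corollary~\ref{cor}}
Condition~(S) holds in case~(i). Condition~(Z) holds in case~(ii) with $\beta=7/8$, by~\cite{OA}, and in case~(iii) with $\beta=1/2$. We apply Theorem~\ref{thm:main}, with $\cA=0$, to each irreducible component of the Zariski closure. \qed

\subsection{Proof of Theorem~\ref{thm:CY}}
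Here $\cA=0$, the group $Q=Q_2$ is the adjoint group of $Sp(4)$, and $\dim D=4$. So the variation is not of Shimura type. Suppose that there are infinitely many hybrid fibres. By~\S\ref{sec:mainproof}, it is enough to bound~$\Delta$ for all but finitely many of them. For those with $L_2$ abelian, this follows from Proposition~\ref{prop:split} and~\cite{OA}.

If $L_2$ is not abelian, then $Z=M_b$ is a maximal torus. The Galois group acts on it through the whole Weyl group, since the proper subgroups of the latter are abelian. In the usual coordinates $\mu=(3/2,1/2)$, and
\[
(1/2,1/2)=(3/2,1/2)-(1/2,3/2)+(-1/2,3/2).
\]
So $(1/2,1/2)=\xi\mu$ for some $\xi\in\Z[\Gal(E/\Q)]$. Let $\chi$ be a weight of the standard representation of $Sp(4)$. Each $(\tau-1)\chi$ lies in the root lattice, and $\sigma\mapsto\langle\sigma\chi,\xi\mu\rangle+1/2$ is the indicator function of a CM type~$\Phi$. As in~\S\ref{sec:fieldproof}, the fields $E_\Phi$ and~$F_0$ generate~$E$. Lemma~\ref{lem:type} gives $\Delta\leq C\Delta^{1/2}$. \qed

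\subsection{Shimura varieties of abelian type}\label{sec:recover}
We finally check that Theorem~\ref{thm:main} contains the main theorem of~\cite{RY2}. Let $Y$ be an irreducible subvariety of a Shimura variety of abelian type. Assume that the hybrid orbit of a pointed Shimura datum $(M,X_M,x)$, in the sense of~\cite{RY2}, meets~$Y$ in a Zariski dense set. Hybrid orbits and weakly special subvarieties depend only on the adjoint datum, and the level is immaterial. So we may assume that the Shimura variety is of Hodge type and carries an abelian scheme~$\cA$.

For a finite non-empty set of points~$z$ of the orbit, the derived Mumford--Tate group of $\prod\cA_z$ is a quotient of the simply connected cover of~$M^{ad}$. The kernel decreases as the set grows, so it stabilises. Let $A_0$ be the product over a set for which the kernel is minimal. For every~$z$ in the orbit, $A_0\times\cA_z$ and $A_0$ then have the same derived Mumford--Tate group. As in~\S\ref{sec:torus}, this implies that $h^1(\cA_z)$ is hybrid.

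Apply Theorem~\ref{thm:main} to the smooth locus~$B$ of~$Y$, with $\cX=B$, $k=0$ and $\cE=\{\Q(i)\}$. It shows that a lift of~$Y$ contains an open subset of an orbit of its monodromy group. So $Y$ is weakly special.

\begin{thebibliography}{DLLZ}

\bibitem[An]{An} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

\bibitem[ADEF]{ADEF} V. Aslanyan, G. Dill, S. Eterovi\'c, G. Fowler, \emph{Generic Zilber--Pink for Shimura varieties}, arXiv:2612.22702.

\bibitem[BBT]{BBT} B. Bakker, Y. Brunebarbe, J. Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023).

\bibitem[BKT]{BKT} B. Bakker, B. Klingler, J. Tsimerman, \emph{Tame topology of arithmetic quotients and algebraicity of Hodge loci}, J. Amer. Math. Soc. 33 (2020); erratum, ibid. 36 (2023).

\bibitem[BT]{BT} B. Bakker, J. Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).

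\bibitem[BKU]{BKU} G. Baldi, B. Klingler, E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem[BMS]{BMS} B. Bhatt, M. Morrow, P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[Ca]{Ca} A. Cadoret, \emph{An open adelic image theorem for abelian schemes}, Int. Math. Res. Not. (2015).

\bibitem[CDK]{CDK} E. Cattani, P. Deligne, A. Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995).

\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu, X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).

\bibitem[Ed]{Ed} B. Edixhoven, \emph{Special points on the product of two modular curves}, Compositio Math. 114 (1998).

\bibitem[EY]{EY} B. Edixhoven, A. Yafaev, \emph{Subvarieties of Shimura varieties}, Ann. of Math. 157 (2003).

\bibitem[EV]{EV} J. Ellenberg, A. Venkatesh, \emph{Reflection principles and bounds for class group torsion}, Int. Math. Res. Not. (2007).

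\bibitem[Fa]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[GV]{GV} S. Gukov, C. Vafa, \emph{Rational conformal field theories and complex multiplication}, Comm. Math. Phys. 246 (2004).

\bibitem[HP]{HP} P. Habegger, J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[Ka]{Ka} K. Kato, \emph{Heights of motives}, arXiv:1306.5691.

\bibitem[Kl]{Kl} B. Klingler, \emph{Hodge loci and atypical intersections: conjectures}, arXiv:1711.09387.

\bibitem[Ko]{Ko} T. Koshikawa, \emph{On heights of motives with semistable reduction}, arXiv:1505.01873.

\bibitem[Li]{Li} A. Lin, \emph{Finiteness of heights in isogeny classes of motives with semistable reduction}, arXiv:2510.10403.

\bibitem[LZ]{LZ} R. Liu, X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

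\bibitem[No]{No} R. Noot, \emph{Abelian varieties: Galois representation and properties of ordinary reduction}, Compositio Math. 97 (1995).

\bibitem[OA]{OA} OpenAI, preprint on the quasi-Riemann hypothesis (2026), Theorem~1.1. We use the statement as quoted in \S2.3 of: OpenAI, \emph{The $E\times\mathrm{CM}$ component of Zilber--Pink for curves in $\mathcal A_2$}, github.com/openai/math (2026).

\bibitem[Or1]{Or1} M. Orr, \emph{Families of abelian varieties with many isogenous fibres}, J. Reine Angew. Math. 705 (2015).

\bibitem[Or2]{Or2} M. Orr, \emph{Height bounds and the Siegel property}, Algebra Number Theory 12 (2018).

\bibitem[PST]{PST} J. Pila, A. Shankar, J. Tsimerman, \emph{Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture}, with an appendix by H. Esnault and M. Groechenig, arXiv:2109.08788.

\bibitem[Ri]{Ri} R. Richard, \emph{Pink and mixed hybrid conjecture for $\mathcal A_g$}, arXiv:2612.15064.

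\bibitem[RY1]{RY1} R. Richard, A. Yafaev, \emph{Generalised Andr\'e--Pink--Zannier conjecture for Shimura varieties of abelian type}, Publ. Math. IH\'ES 141 (2025).

\bibitem[RY2]{RY2} R. Richard, A. Yafaev, \emph{Heights on `hybrid orbits' in Shimura varieties}, arXiv preprint (June 2024).

\bibitem[RY3]{RY3} R. Richard, A. Yafaev, \emph{Hybrid conjecture in a mixed Shimura variety}, arXiv:2604.23376.

\bibitem[Sc]{Sc} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[Se]{Se} J.-P. Serre, \emph{\OE uvres}, vol.~IV, Springer (2000), nos.~133--138.

\bibitem[Ts]{Ts} J. Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal A_g$}, Ann. of Math. 187 (2018).

\bibitem[Ul]{Ul} E. Ullmo, \emph{Applications du th\'eor\`eme d'Ax--Lindemann hyperbolique}, Compositio Math. 150 (2014).

\bibitem[Wi]{Wi} J.-P. Wintenberger, \emph{D\'emonstration d'une conjecture de Lang dans des cas particuliers}, J. Reine Angew. Math. 553 (2002).

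\end{thebibliography}

\end{document}
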